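\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\bbL}{\mathbb L}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\row}{row}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dv}{div}

\title[Slow mixing of high-dimensional lozenge tilings]{Exponentially slow mixing of the Glauber dynamics for high-dimensional lozenge tilings}
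\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lozenge tilings of a hexagon are in bijection with the down-sets of the cube $\{0,\dots,n-1\}^3$, and their single-flip Glauber dynamics mixes in time $n^{2+o(1)}$. The mean curvature heuristic predicts the same exponent for reversible interface dynamics in any dimension. For the down-sets of the $D$-dimensional cube, also known as boxed partitions or monotone surfaces, this prediction is a conjecture of Linde, Moore and Nordahl.

We disprove it. For every sufficiently large fixed $D$, the mixing time of the unbiased Glauber dynamics on the down-sets of $\{0,\dots,n-1\}^D$ is $\exp(\Theta(n^{D-2}))$ as $n\to\infty$. The surface locks to the lattice in the middle of the cube, and moving it by one layer requires crossing an entropic barrier. The lower bound applies to every reversible dynamics with local updates.
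\end{abstract}

\maketitle

\section{Introduction}

Let $Q_D=\{0,\dots,n-1\}^D$, with the coordinatewise order. A \emph{down-set} is a set $I\subset Q_D$ such that $x\le y\in I$ implies $x\in I$. One can picture it as a stack of unit cubes pushed into a corner of a box. The visible boundary of the stack is a monotone surface of dimension $D-1$. Its projection along $(1,\dots,1)$ is a tiling by $D$ types of parallelepipeds, and for $D=3$ it is a lozenge tiling of the regular hexagon. The \emph{Glauber dynamics} adds and removes single cubes at equal rates. Its stationary measure is uniform, and we are interested in its mixing time $T_{mix}$ for fixed $D$ and large $n$.

For $D=2$ the dynamics is the simple exclusion process, and $T_{mix}$ is of order $n^2\log n$ \cite{Wilson}. For $D=3$, polynomial bounds go back to \cite{LRS,RT,Wilson}. The bound $n^{2+o(1)}$ was proved by Caputo, Martinelli and Toninelli for domains with an affine limit shape \cite{CMT}, by Laslier and Toninelli for limit shapes without frozen regions \cite{LT}, and recently by Aggarwal and Toninelli for the hexagon itself \cite{AT}.

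These works are guided by the idea that a reversible interface moves by anisotropic mean curvature on the time scale $n^2$. This idea does not refer to the dimension, and both \cite{LT} and \cite{AT} put forward the exponent $2$ as the expected answer in any dimension. For the model above, Linde, Moore and Nordahl \cite{LMN} conjectured a mixing time which, in our units, is $O(n^2\log n)$ for every $D$. To our knowledge, for no $D\ge4$ was it known whether $T_{mix}$ is polynomial in $n$.

The main result of this work is that, for all $D\ge D_0$,
\[
T_{mix}=\exp\big(\Theta(n^{D-2})\big).
\]
The reason is that the surface is rigid in high dimension. In the middle of the box, essentially one layer $\{x_1+\dots+x_D=k\}$ fluctuates, the layers below it are almost full, and those above it are almost empty. To change $k$, the dynamics must drag a step of dimension $D-2$ across the box. We show that this costs an amount of entropy of order $n^{D-2}$.

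\subsection{The broader context}

Diffusive mixing is known for one-dimensional $\nabla\varphi$ interfaces with convex potential \cite{CLL} and for the Gaussian free field on $\Z^2$ \cite{GG}. In every dimension, it holds up to logarithms for the disappearance of a cubic droplet in the zero-temperature Ising model \cite{Lacoin}. This last result is close to our setting: down-sets are the ground states of the Ising model in $Q_D$ with plus spins on the $D$ lower faces and minus spins on the $D$ upper faces. The \emph{biased} dynamics on down-sets is rapidly mixing in every dimension when the bias is large enough \cite{GPR}. Exponentially slow interface dynamics are known at low temperature, for instance above a wall \cite{CLMST}. The present model has no temperature, and its boundary condition is the standard one. Its rigidity was observed numerically for $D=4$ in \cite{LMN}; see \cite{Lammers} for rigorous results on its surface tension.

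The closest results are those on the hard-core model in high dimension: phase coexistence \cite{GK} and slow mixing on the torus \cite{BCF,Galvin}. From this literature we take the shift of one phase by a lattice vector, and the idea, due to Sapozhenko \cite{Sap}, of describing a contour only approximately. Our counting argument descends from Kahn's entropy method \cite{Kahn}, and its use in a neighborhood of the contours follows Peled and Spinka \cite{PS}. Nearly uniform flows between the layers of $Q_D$ were used to count down-sets by Falgas-Ravry, R\"aty and Tomon \cite{FRT}.

Two features prevent a direct use of those results. First, the heights are unbounded and the boundary condition is macroscopically curved. Second, the barrier is the difference of two much larger terms, a gain along the step and a loss on a face of the cube. Known estimates on the number of down-sets have a relative error of order $(\log D)^{O(1)}/D$, which exceeds this difference. We therefore need counts whose relative error is smaller than any power of $D$.

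\subsection*{Organization of the article}
Section \ref{sec:results} contains the statements. Section \ref{sec:prelim} collects standard facts and outlines the argument. In Section \ref{sec:mix} we prove the upper bound, and reduce the lower bound to an equilibrium inequality, Theorem \ref{th:core}. That inequality is proved in Section \ref{sec:core} from four propositions, whose proofs are given in Section \ref{sec:tech}.

\section{Statement of the problem and results}\label{sec:results}

\subsection{Preliminary definitions}
Write $e_1,\dots,e_D$ for the standard basis and $|x|=\sum_i x_i$ for the \emph{rank} of a site. The \emph{layers} are $L_k=\{x\in Q_D:|x|=k\}$, and
\[
m=\lfloor D(n-1)/2\rfloor
\]
is the middle rank. If $u$ and $v=u+e_i$ both lie in the cube, we call $u$ a \emph{lower neighbor} of $v$, and $v$ an \emph{upper neighbor} of $u$. The set of lower neighbors of $v$ is $N(v)$. We use the same terms in $Q_{D-1}$.

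Let $\Omega$ be the set of down-sets of $Q_D$ and $\pi$ the uniform measure on it. Given $I\in\Omega$, a site $v$ is \emph{supported} if $N(v)\subset I$. Set
\[
p_k(I)=\frac{|I\cap L_k|}{|L_k|},\qquad b_k(I)=\frac{|\{v\in L_k: v\text{ is supported}\}|}{|L_k|}.
\]

\subsection{The dynamics and the mixing time bounds}
Every site $x\in Q_D$ carries an independent Poisson clock of rate one. When it rings, we choose one of $I\cup\{x\}$ and $I\setminus\{x\}$ by a fair coin, and move to it if it is a down-set. For $D=3$ this is the dynamics of \cite{LT}. It is irreducible, monotone and reversible with respect to $\pi$. The mixing time $T_{mix}$ is the first time at which the total variation distance from $\pi$ is at most $1/4$ for all initial conditions.

\begin{theorem}\label{th:main}
There are absolute constants $c>0$ and $D_0$ such that, for every $D\ge D_0$ and all $n\ge n_0(D)$,
\[
\exp\big(cD^{-5/2}n^{D-2}\big)\le T_{mix}\le \exp\big(6\,n^{D-2}\big).
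\]
The upper bound holds for every $D\ge3$.
\end{theorem}

The lower bound comes from a bottleneck of the uniform measure.

\begin{theorem}\label{th:bottle}
There are absolute constants $c,C>0$ such that, for $D\ge D_0$ and $n\ge n_0(D)$,
\begin{gather}
\pi\big(\tfrac1{20}\le b_m\le \tfrac{19}{20}\big)\le \exp\big(-cD^{-5/2}n^{D-2}\big),\label{eq:neck}\\
\pi\big(b_m>\tfrac{19}{20}\big)\ge\tfrac13,\qquad
\pi\big(b_m<\tfrac1{20}\big)\ge \exp\big(-CD^{-3}(\log D)\,n^{D-2}\big).\label{eq:sides}
\end{gather}
\end{theorem}

\begin{remark}\label{rem:local}
The same lower bound on $T_{mix}$ holds for any $\pi$-reversible dynamics whose total jump rate is polynomial in $n$ and whose moves change at most $D^{-2}n^{D-1}$ cubes. This includes tower moves as in \cite{LRS} and heat-bath updates of bounded blocks.
\end{remark}

\begin{remark}
The constant $D_0$ given by the proof is very large. We expect slow mixing for all $D\ge4$, but we do not prove this. In particular, the case $D=4$ remains open.
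\end{remark}

\section{Preliminaries and strategy of the proof}\label{sec:prelim}

Except in Section \ref{sec:upper}, $D$ is larger than an absolute constant and $n$ is large in terms of $D$. The letters $c,C$ denote positive absolute constants. The letter $\eps$ denotes a positive function of $D$ alone that is $O(D^{-j})$ for every $j$. All three may change from line to line. The symbols $o(\cdot)$ and $O_D(\cdot)$ refer to $n\to\infty$ with $D$ fixed.

If $\gap$ is the spectral gap of the generator, then \cite[Ch.~12, 20]{LP}
\begin{equation}\label{eq:gap}
\frac{\log 2}{\gap}\le T_{mix}\le\frac{\log(4|\Omega|)}{\gap}.
\end{equation}
Each two-dimensional section of a down-set is bounded by a lattice path with $2n$ steps. Hence
\begin{equation}\label{eq:crude}
Q_d\text{ has at most }4^{n^{d-1}}\text{ down-sets},\qquad d\ge2.
\end{equation}
Let $\rho_D$ be the density at $D/2$ of a sum of $D$ independent uniform variables on $[0,1]$. Then
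\begin{equation}\label{eq:layer}
|L_k|=(\rho_D+o(1))\,n^{D-1}\quad\text{for }|k-m|\le3,\qquad cD^{-1/2}\le\rho_D\le CD^{-1/2}.
\end{equation}

We view the hyperplane $\bbL=\{x\in\Z^D:|x|=k\}$ as a graph in which $x$ is \emph{adjacent} to $x+e_i-e_j$ for $i\ne j$. Its graph distance is half the $\ell^1$ distance. A ball of radius $R$ has at most $D^{2R}$ and at least $\binom{D-1}{R}$ points. With $X=\bbL\setminus L_k$, the distance from $v\in L_k$ to $X$ is $\min_i\min(v_i+1,n-v_i)$. So at most $2RDn^{D-2}$ points of $L_k$ are within distance $R$ of $X$.

\subsection{Sketch of the proof of the lower bound}
Consider the layers $L_{k-1}$ and $L_k$, and let $s$ be the indicator of the supported sites of $L_k$. Where $s=0$ the surface is low, and where $s=1$ it is high. If both regions are large, a step separates them. We remove the step by lowering the high region by one unit in the direction $e_D$. Near the step we erase both layers and refill $L_{k-1}$ freely. We then compare the number of refills with the number of configurations that have the same image.

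Far from the step the map is a translation or the identity. This is essential, because even a tiny error per site would exceed the barrier as $n\to\infty$.

Two kinds of information are lost: the erased layers, and the part of $I$ that is pushed through the face $x_D=0$. We encode both with the help of a nearly doubly stochastic system of weights $w$ on the edges between consecutive layers. The code for the erased layers saves a number of bits proportional to the $w$-weighted area $\Gamma$ of the step. The loss on the face is compensated, up to the amount by which $w$ fails to be doubly stochastic. We construct weights for which this defect is $O(D^{-3}\log D)\,n^{D-2}$. An isoperimetric inequality gives $\Gamma\ge cD^{-5/2}n^{D-2}$, so the saving wins.

\section{Mixing time bounds}\label{sec:mix}

The following inequality is the heart of the paper.

\begin{theorem}\label{th:core}
Let $|k-m|\le2$ and $\mathcal E=CD^{-3}(\log D)\,n^{D-2}$. There is a function $\Gamma_k:\Omega\to[0,\infty)$ with the following properties.
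\begin{itemize}
\item[(a)] If $1/20\le b_k(I)\le19/20$, then $\Gamma_k(I)\ge cD^{-5/2}n^{D-2}$.
\item[(b)] For every $\theta\in[0,1]$,
\[
\sum_{I:\,p_{k+1}(I)\le\theta}2^{\Gamma_k(I)/8}\le 2^{\mathcal E}\,\big|\{J\in\Omega:p_k(J)\le\theta+\tfrac1{100}\}\big|.
\]
\end{itemize}
\end{theorem}

\subsection{The lower bound}

\begin{proof}[Proof of Theorem \ref{th:bottle}, given Theorem \ref{th:core}]
Take $\theta=1$ in (b). Since $D^{-3}\log D\ll D^{-5/2}$, (a) and Markov's inequality give
\begin{equation}\label{eq:neckk}
\pi\big(\tfrac1{20}\le b_k\le\tfrac{19}{20}\big)\le\exp(-cD^{-5/2}n^{D-2}),\qquad |k-m|\le2.
\end{equation}
This proves \eqref{eq:neck}.

The map $v\mapsto v-e_D$ and \eqref{eq:layer} show that $p_{k+1}\le b_{k+1}\le p_k+o(1)$ near the middle. Reflecting the cube through its center and taking complements gives $\pi(p_k)+\pi(p_{D(n-1)-k})=1$. Therefore
\[
\pi(b_m)\ge\pi(p_m)\ge\tfrac12-o(1),\qquad \pi(b_{m+2})\le\pi(p_{m+1})+o(1)\le\tfrac12+o(1).
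\]
Together with \eqref{eq:neckk}, this gives $\pi(b_m>19/20)\ge1/3$ and $\pi(b_{m+2}<1/20)\ge1/3$. Now use $p_{m+2}\le b_{m+2}$ and apply (b) twice, with $k=m+1$ and $k=m$. We get
\[
\pi(p_m\le0.07)\ge\tfrac13\,2^{-2\mathcal E}.
\]
Given $I\setminus L_m$, each supported site of $L_m$ is either forced to be in $I$, or is in $I$ with probability $1/2$ independently of the others. So $\pi(p_m\le0.07,\ b_m\ge1/2)\le e^{-c|L_m|}$. Subtracting this and the probability in \eqref{eq:neck}, we obtain $\pi(b_m<1/20)\ge2^{-2\mathcal E}/5$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{th:main}]
Let $A=\{b_m<1/20\}$. One flip changes $b_m$ by at most $D/|L_m|$, so every transition out of $A$ ends in the event of \eqref{eq:neck}. The test function $\mathbf 1_A$ gives
\[
\gap\le \frac{n^D\,\pi(1/20\le b_m\le19/20)}{\pi(A)\pi(A^c)}\le\exp(-cD^{-5/2}n^{D-2}),
\]
and we conclude by \eqref{eq:gap}. A move as in Remark \ref{rem:local} changes $b_m$ by $O(D^{-1/2})$, so the same argument applies to it.
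\end{proof}

\subsection{The upper bound}\label{sec:upper}
Let $D\ge3$. Write $I_t=\{y:(y,t)\in I\}$ and $I_{-1}=Q_{D-1}$. Then $I$ is a chain $I_{-1}\supset I_0\supset\dots\supset I_{n-1}$ of down-sets of $Q_{D-1}$. By \eqref{eq:crude}, each slice has at most $S=4^{n^{D-2}}$ values. For $0\le t\le n-1$ define
\[
I^{(t)}=(I_0,\dots,I_{t-1},I_{t-1},I_t,\dots,I_{n-2})\supset I .
\]

Let $A\subset\Omega$ be increasing, $f=\mathbf 1_A$, and $f_t=\pi(f\mid I_0,\dots,I_t)$, with $f_{-1}=\pi(A)$. Condition on $I_0,\dots,I_{t-1}$, and let $\nu$ be the uniform law on chains of $n-1-t$ down-sets contained in $I_{t-1}$. Whatever $I_t$ is, the conditional law of $(I_{t+1},\dots,I_{n-1})$ is $\nu$ conditioned on a decreasing event. On the other hand, the law of $(I_t,\dots,I_{n-2})$ is $\nu$ weighted by the number of choices for $I_{n-1}$, which is an increasing function. The FKG inequality gives
\[
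f_t\le\pi\big(f(I^{(t)})\mid I_0,\dots,I_{t-1}\big).
\]
Hence $\pi(|f_t-f_{t-1}|)=2\pi((f_t-f_{t-1})_+)\le2\pi(I\notin A,\ I^{(t)}\in A)$. Summing over $t$,
\[
\pi(A)\pi(A^c)\le\sum_{t=0}^{n-1}\pi(I\notin A,\ I^{(t)}\in A).
\]

Go from $I$ to $I^{(t)}$ by enlarging slice $j$ from $I_j$ to $I_{j-1}$, one cube at a time, for $j=t,\dots,n-1$ in this order. All intermediate states are down-sets. Any one of them determines $I$ once $t,j,I_{j-1},I_j$ are given. Let $\partial A$ be the set of states outside $A$ that are one flip away from $A$. It follows that
\[
\pi(A)\pi(A^c)\le n^2S^2\,\pi(\partial A)\qquad\text{for all increasing }A.
\]

The gap is attained by an increasing eigenfunction. Indeed, increasing functions span all functions, so one of them has a non-zero projection on the corresponding eigenspace, and this projection is increasing because the semigroup is monotone. The proof of Cheeger's inequality \cite[Ch.~13]{LP} uses only the level sets of such an eigenfunction. Thus $\gap\ge c\,n^{-D-4}S^{-4}$. Since $4\log4<6$, the upper bound follows from \eqref{eq:gap} and \eqref{eq:crude}. \qed

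\section{Proof of Theorem \ref{th:core}}\label{sec:core}

\subsection{Weights and counting estimates}
The four propositions of this subsection are proved in Section \ref{sec:tech}. Given weights $w(u,v)$ on the pairs $u\in N(v)$, write $\row(u)=\sum_vw(u,v)$ and $\col(v)=\sum_uw(u,v)$.

\begin{proposition}\label{pr:weights}
Let $d\in\{D-1,D\}$. There are weights $w$ on $Q_d$ and a smooth map $W$ from $[0,1]^d$ to probability vectors such that:
\begin{itemize}
\item[(a)] $w(u,u+e_i)=W_i(u/n)+O_D(1/n)$, and both $w$ and $W_i$ take values in $[cD^{-5},C/D]$;
\item[(b)] $w(u,u+e_i)\ge c\min(u_i+1,n-1-u_i)/(nD)$;
\item[(c)] $\row\le1$ and $\col\le1$;
\item[(d)] if $d=D$ and $|k-m|\le2$, then $\sum_{v\in L_k}(1-\col(v))\le CD^{-3}(\log D)n^{D-2}$;
\item[(e)] if $d=D-1$, then $\sum_{|v|>m-2}(1-\col(v))\le2D^{-4}n^{D-2}$.
\end{itemize}
\end{proposition}

Let $V_0,V_1$ be consecutive layers of $Q_d$, the second one being the higher. For $Y:V_1\to\{0,1\}$ and $u\in V_0$, set
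\[
\alpha_u=\sum_vw(u,v)Y_v,\qquad\beta_u=\row(u)-\alpha_u .
\]
With $M=D^{1/10}$, the weighted area of the boundary of $Y$ is defined as
\begin{equation}\label{eq:Gamma}
\Gamma(Y)=\sum_{u\in V_0}\min(M\alpha_u,\beta_u).
\end{equation}

\begin{proposition}\label{pr:iso}
Let $d=D$, $|k-m|\le2$ and $Y:L_k\to\{0,1\}$.
\begin{itemize}
\item[(a)] $\Gamma(Y)\ge cD^{-5/2}n^{D-2}\Var(Y)$, where the variance is under the uniform law on $L_k$.
\item[(b)] Let $x\in L_k$ be at distance more than $50$ from $X$. Suppose that, within distance $21$ of $x$, $Y$ is the indicator of the supported sites of some down-set. Suppose also that $Y_x\ne Y_{x'}$ for some $x'$ adjacent to $x$. Then the sites $u$ having an upper neighbor within distance $20$ of $x$ contribute at least $M/4$ to \eqref{eq:Gamma}.
\end{itemize}
\end{proposition}

A site is \emph{irregular} if at least two of its coordinates are within $D$ of $\{0,n-1\}$. A layer of $Q_D$ contains $O_D(n^{D-3})$ irregular sites, and so does the whole of $Q_{D-1}$. In the next statement, $H$ stands for a set of \emph{holes}, that is, of sites missing from a down-set.

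\begin{proposition}\label{pr:code}
Let $d\in\{D-1,D\}$. Fix $\cC\subset V_1$ and $F\subset U\subset V_0$, with $N(v)\subset U$ for all $v\in\cC$. Fix also the values of $Y$ on $V_1\setminus\cC$. For $F\subset H\subset U$, extend $Y$ to $\cC$ by $Y_v=\mathbf 1\{N(v)\cap H=\emptyset\}$. Call $H$ \emph{admissible} if $\alpha_u=0$ for all $u\in H$, and $Y$ is constant on the upper neighbors of each $u\in V_0\setminus U$. Then $\sum_{H\text{ admissible}}2^{-\ell(H)}\le1$, where
\[
\ell(H)=\sum_{u\in U\setminus F}(1-\alpha_u)-\tfrac14\Gamma(Y)+\eps(|U|+|\cC|)+|\{v\in\cC\text{ irregular}\}|.
\]
\end{proposition}

\begin{proposition}\label{pr:face}
Let $k\ge m-2$. Let $Z^-$ be a down-set of $Q_{D-1}$ contained in $\{|y|<k\}$, and suppose that it supports $b$ sites of rank $k$. The number of down-sets $Z$ of $Q_{D-1}$ with $Z\cap\{|y|<k\}=Z^-$ is at most $2^{\,b+3D^{-4}n^{D-2}}$.
\end{proposition}

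\subsection{Contours}\label{sec:contours}
Fix $k$ with $|k-m|\le2$, and let $V_0=L_{k-1}$, $V_1=L_k$ and $X=\bbL\setminus V_1$. Given $I$, let $s:V_1\to\{0,1\}$ be the indicator of the supported sites. Let $\cK$ be the set of $v\in V_1$ that have an adjacent site in $V_1$ with a different value of $s$.

A set is \emph{$R$-connected} if it is connected when points at distance at most $R$ are joined. The $400$-connected components of $\cK\cup X$ are called \emph{clusters}. A cluster is \emph{outer} if it meets $X$, and \emph{inner} otherwise. Choose, by some fixed rule, a maximal set $\cP^*$ of points of $\cK$ that are at distance more than $50$ from each other and from $X$. Every point of $\cK$ is within distance $50$ of $\cP^*\cup X$.

Typical configurations have a positive density of small clusters, and these must be left untouched. Let $\sigma=D^{1/20}$ and
\[
N_j=\sum_{\gamma\text{ inner},\ \diam\gamma\ge j}|\gamma\cap\cP^*|,\qquad
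\kappa=\min\{j\ge1:N_j\ge|V_1|e^{-\sigma j}\},
\]
with $\min\emptyset=\infty$. The \emph{selected} clusters are the outer ones and the inner ones of diameter at least $\kappa$. Let $\cP$ be the set of points of $\cP^*$ that lie in selected clusters.

\begin{lemma}\label{le:fill}
There is a function $Y:V_1\to\{0,1\}$ such that:
\begin{itemize}
\item[(a)] $Y=s$ within distance $400$ of the selected clusters;
\item[(b)] for adjacent $v,v'\in V_1$, the difference $Y_{v'}-Y_v$ equals $s_{v'}-s_v$ if both lie in a selected cluster, and is zero otherwise;
\item[(c)] $|\{Y\ne s\}|\le\eps|V_1|$.
\end{itemize}
\end{lemma}

\begin{proof}
We use the cycle space argument of \cite{Timar}. Let $\gamma$ be an unselected cluster. Consider the $1$-form on $\bbL$ that equals the gradient of $s$ on edges with both ends in $\gamma$, and vanishes elsewhere. It coincides with the gradient of $s$ within distance $2$ of $\gamma$, so it sums to zero around all cycles of length $3$ or $4$. These generate the cycles of $\bbL$. The form is therefore the gradient of an integer-valued function $f_\gamma$, which we normalize to vanish on the unique infinite component of $\bbL\setminus\gamma$.

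Let $\bar\gamma$ be the complement of that component. From any point of $\bar\gamma$, both rays in the directions $\pm(e_1-e_2)$ meet $\gamma$. Hence $\diam\bar\gamma=\diam\gamma$ and $|\bar\gamma|\le2|\gamma|\diam\gamma$.

The $400$-neighborhood of a selected cluster $\gamma'$ is connected and avoids $\gamma$. So it either lies in $\bar\gamma$ or is disjoint from it. It cannot lie in $\bar\gamma$: if $\gamma'$ is inner, then $\diam\gamma'>\diam\gamma$, and if $\gamma'$ is outer, then it contains a ray in $X$.

Thus $Y=s-\sum_\gamma f_\gamma$ satisfies (a) and (b). Following a shortest path from any site to the selected clusters shows that $Y\in\{0,1\}$. Finally $|\gamma|\le D^{100}|\gamma\cap\cP^*|$, so by the definition of $\kappa$,
\[
|\{Y\ne s\}|\le\sum_\gamma|\bar\gamma|\le2D^{100}\sum_{1\le j<\kappa}N_j\le2D^{100}|V_1|\sum_{j\ge1}e^{-\sigma j}.\qedhere
\]
\end{proof}

We define $\Gamma_k(I)=\Gamma(Y)$. Part (a) of Theorem \ref{th:core} follows from Lemma \ref{le:fill}(c) and Proposition \ref{pr:iso}(a). Applying Proposition \ref{pr:iso}(b) at the points of $\cP$, which are more than $50$ apart, we also get
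\begin{equation}\label{eq:net}
\Gamma_k(I)\ge M|\cP|/4 .
\end{equation}

\begin{lemma}\label{le:nets}
Summing over all sets $\cP$ that arise from some $I\in\Omega$, one has
\[
\sum_\cP2^{-M|\cP|/40}\le2^{\eps n^{D-2}}.
\]
\end{lemma}

\begin{proof}
Replace each point of a chain in a cluster by a point of $\cP^*\cup X$ within distance $50$. This shows that each $500$-connected component of $\cP$ either has a point within distance $500$ of $X$, or has at least $\kappa/500$ points.

There are at most $(eD^{1000})^j$ sets of size $j$ that are $500$-connected and contain a given point. Put $\zeta=eD^{1000}2^{-M/64}$, so that $\zeta\le e^{-500\sigma}/2$. For fixed $\kappa$, summing over the components independently gives
\[
\sum_\cP2^{-M|\cP|/64}\le\exp\big(2000\,\zeta Dn^{D-2}+2|V_1|e^{-\sigma\kappa}\big).
\]
Every $\cP$ that arises with this value of $\kappa$ satisfies $|V_1|e^{-\sigma\kappa}\le|\cP|$. Also $e^22^{-M/40}\le2^{-M/64}$, and $\kappa$ takes at most $Dn+1$ values. The lemma follows.
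\end{proof}

We now define the region to be erased. Let $\cU_0$ be the set of sites of $V_1$ within distance $60$ of $\cP\cup X$. Let $\cU$ be the union of $\cU_0$ and of all components of $V_1\setminus\cU_0$ with at most $D^{260}$ sites. The set $\cU$ depends only on $\cP$. The restriction of $Y$ to $V_1\setminus\cU$ is called the \emph{labeling}.

\begin{lemma}\label{le:U}
\begin{itemize}
\item[(a)] $|\cU|\le D^{383}(|\cP|+n^{D-2})$.
\item[(b)] Given $\cP$, there are at most $2^{D^{-8}(|\cP|+n^{D-2})}$ labelings.
\item[(c)] If $v\in V_1\setminus\cU$, then $Y$ is constant on $v$ and the sites adjacent to it.
\item[(d)] $Y=s$ within distance $1$ of $\cU$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $|\cU_0|\le D^{120}(|\cP|+n^{D-2})$. So at most $D^{122}(|\cP|+n^{D-2})$ edges leave the components of $V_1\setminus\cU_0$, and (a) follows.

Selected clusters lie within distance $50$ of $\cP\cup X$. By Lemma \ref{le:fill}(b), this gives (c), also for $v\in V_1\setminus\cU_0$.

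A point is determined by the two lines through it in the directions $e_1-e_D$ and $e_2-e_D$. Hence at least $|A|^{1/2}$ edges leave any finite set $A\subset\bbL$. Thus $V_1\setminus\cU$ has at most $D^{-8}(|\cP|+n^{D-2})$ components. Since $Y$ is constant on each of them, (b) follows.

A ball of radius $300$ around a point of an unselected cluster avoids $\cU_0\cup X$ and has more than $D^{260}$ points. So the components added to $\cU_0$ do not meet $\cK$. On each of them, together with its adjacent sites, both $s$ and $Y$ are constant. Since $Y=s$ within distance $1$ of $\cU_0$ by Lemma \ref{le:fill}(a), we get (d).
\end{proof}

\subsection{Removing the step}\label{sec:map}
We call $y\in Q_{D-1}$ a \emph{column}. A down-set $I$ is described by the non-increasing function $\lambda(y)=|\{t:(y,t)\in I\}|$, with values in $\{0,\dots,n\}$. Put
\[
z(y)=k-|y|,\qquad v_y=(y,z(y)),\qquad u_y=v_y-e_D,\qquad h(y)=\lambda(y)-z(y)+1 .
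\]
Monotonicity of $\lambda$ reads
\begin{equation}\label{eq:lip}
h(y+e_i)\le h(y)+1 .
\end{equation}
For sites in the cube, $u_y\in I$ if and only if $h(y)\ge1$, and $v_y\in I$ if and only if $h(y)\ge2$.

We divide the columns into three classes. A column is
\begin{itemize}
\item \emph{erased} if $v_y\in\cU$, or if $z(y)=n$;
\item \emph{high} if $v_y\in V_1\setminus\cU$ and $Y_{v_y}=1$, or if $z(y)<0$;
\item \emph{low} if $v_y\in V_1\setminus\cU$ and $Y_{v_y}=0$, or if $z(y)>n$.
\end{itemize}
Columns with $z\in\{0,n-1,n\}$ are erased. The sites $v_y$ and $v_{y+e_i}$ are adjacent. By Lemma \ref{le:U}(c) and (d), a high column is never next to a low one, and
\begin{equation}\label{eq:collar}
\text{next to an erased column, $h\ge1$ on high columns and $h\le1$ on low columns.}
\end{equation}

We also claim that
\begin{equation}\label{eq:floor}
\lambda(y)\ge1\quad\text{on high columns with }z(y)\ge1 .
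\end{equation}
Suppose that $\lambda(y)=0$, and increase the coordinates of $y$ one unit at a time until $z=1$. Along this path $\lambda=0$, so $s=0$, so $Y$ is constant by Lemma \ref{le:fill}(b). The last site is in $\cU$, where $Y=s=0$. Hence $y$ is not high.

Define a new height $g$ as follows. On low columns $g=h$, and on high columns $g=h-1$. On erased columns we require:
\begin{equation}\label{eq:rules}
\begin{gathered}
g(y)=h(y)-1\quad\text{if $h(y)\ge3$, or if $h(y+e_i)\ge3$ for some $i$};\\
g(y)=h(y)\quad\text{if $h(y)\le-1$, or if $h(y-e_i)\le-1$ for some $i$};\\
g(y)\in\{0,1\}\quad\text{otherwise}.
\end{gathered}
\end{equation}
By \eqref{eq:lip}, the first case implies $h(y)\ge2$ and the second implies $h(y)\le0$. So the rules are consistent, and $g\in\{0,1\}$ whenever $h\in\{0,1,2\}$. An erased column with $z\ge1$ that falls in the third case is called \emph{free}.

The function $g$ satisfies \eqref{eq:lip}. This is clear for two high or two low columns. In any other pair $y,y+e_i$, both columns obey \eqref{eq:rules}, thanks to \eqref{eq:collar}. If $h(y+e_i)\ge3$, both heights are lowered by one. If $h(y)\le-1$, both are unchanged. Otherwise $g(y)\ge0$ and $g(y+e_i)\le1$.

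It follows that $\lambda'=\max(0,g+z-1)$ is non-increasing. It is at most $n$, so it defines a down-set $J$. By \eqref{eq:floor},
\begin{equation}\label{eq:lambda}
\lambda'=g+z-1\ \text{ where }z\ge1,\qquad\qquad\lambda'=(\lambda-1)_+\ \text{ where }z\le0 .
\end{equation}
On high and erased columns, $v_y\in J$ implies $v_y+e_D\in I$. On low columns, $v_y\in J$ implies $s_{v_y}=1\ne Y_{v_y}$. By Lemma \ref{le:fill}(c) and \eqref{eq:layer},
\begin{equation}\label{eq:lower}
p_k(J)\le p_{k+1}(I)+1/100 .
\end{equation}

Fix $\cP$ and the labeling. The \emph{retained data} $\omega$ of $I$ consist of:
\begin{itemize}
\item the function $(\lambda-1)_+$ on the columns with $z\le0$;
\item the function $h$ on the high and low columns with $z\ge1$;
\item on each erased column with $z\ge1$, the value of $h$ if $h\notin\{0,1,2\}$, and otherwise just the fact that $h\in\{0,1,2\}$.
\end{itemize}
The data $\omega$ determine the set of free columns, whose number we call $\mathrm{fr}(\omega)$. They also determine the $2^{\mathrm{fr}(\omega)}$ possible down-sets $J$. Conversely, by \eqref{eq:lambda}, each such $J$ determines $\omega$. Using \eqref{eq:lower}, we obtain
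\begin{equation}\label{eq:image}
\sum_\omega2^{\mathrm{fr}(\omega)}\le\big|\{J:p_k(J)\le\theta+\tfrac1{100}\}\big|,
\end{equation}
where the sum is over the data of those $I$ that have the given $\cP$ and labeling and satisfy $p_{k+1}(I)\le\theta$.

\subsection{Counting the preimages}
Fix $\cP$, the labeling and $\omega$. Define
\begin{align*}
U&=\{u_y: y\text{ erased},\ z(y)\ge1\},\\
F&=\{u\in U:\text{some lower neighbor of $u$ is not in }I\},\\
G&=\{v\in\cU:v_D\ge1\text{ and some upper neighbor of $v$ is in }I\},\\
\cC&=\{v\in\cU:\text{every site of $V_1$ adjacent to $v$ is in }\cU\}.
\end{align*}
The sets $F$ and $G$ are determined by $\omega$. They correspond to the second and the first case of \eqref{eq:rules}, so
\[
\mathrm{fr}(\omega)=|U\setminus F|-|G| .
\]

A down-set $I$ with the given data is determined by three further pieces of information.
\begin{enumerate}
\item The holes $H=U\setminus I$. Together with $\omega$, they determine $I$ in all ranks below $k$, and hence determine $s$.
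\item The status of the supported sites of $\cU\setminus G$ with $v_D\ge1$.
\item The part of $I$ of rank at least $k$ in the face $x_D=0$.
\end{enumerate}
The sites of $V_1$ in that face all belong to $\cU$, and the sites of $G$ are supported. By Proposition \ref{pr:face} and Lemma \ref{le:U}(d), the number of choices for (2) and (3), given $H$, is at most
\begin{equation}\label{eq:23}
2^{\sum_{v\in\cU}Y_v-|G|+3D^{-4}n^{D-2}}.
\end{equation}

For (1) we apply Proposition \ref{pr:code}. Let us check its hypotheses. If $v\in\cC$ and $u\in N(v)$, then $u+e_D$ is equal or adjacent to $v$, so $u\in U$. By Lemma \ref{le:U}(c), the labeling determines $Y$ outside $\cC$. Every upper neighbor of a site of $U$ is within distance $1$ of $\cU$, so $Y=s$ there. Thus $Y$ is given on $\cC$ by the required formula, and $\alpha=0$ on $H$. Finally, $u\mapsto u+e_D$ is a bijection from $V_0\setminus U$ to $V_1\setminus\cU$. By Lemma \ref{le:U}(c), for $u\notin U$ the function $Y$ equals $Y_{u+e_D}$ on all upper neighbors of $u$. So $H$ is admissible.

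The last observation also gives $\alpha_u\le Y_{u+e_D}$ for $u\notin U$. Put $\Delta=\sum_{v\in V_1}(1-\col(v))$. Since $\alpha=0$ on $F$,
\[
\sum_{u\in U\setminus F}\alpha_u=\sum_{v\in V_1}\col(v)Y_v-\sum_{u\notin U}\alpha_u\ge\sum_{v\in\cU}Y_v-\Delta .
\]
This is the cancellation on which the proof rests. Adding $\ell(H)$ to the exponent in \eqref{eq:23}, and using Lemma \ref{le:U}(a), we get at most
\[
\mathrm{fr}(\omega)-\tfrac14\Gamma_k(I)+\Delta+4D^{-4}n^{D-2}+\eps|\cP| .
\]
Proposition \ref{pr:code} therefore yields
\[
\sum_{I\text{ with the given data}}2^{\Gamma_k(I)/4}\le2^{\mathrm{fr}(\omega)+\Delta+4D^{-4}n^{D-2}+\eps|\cP|}.
\]

Now sum over $\omega$ using \eqref{eq:image}, and over the labelings using Lemma \ref{le:U}(b). By \eqref{eq:net}, we have $\Gamma_k/4\ge\Gamma_k/8+M|\cP|/32$. Hence
\[
\sum_{I:\,p_{k+1}(I)\le\theta}2^{\Gamma_k(I)/8}\le\big|\{p_k\le\theta+\tfrac1{100}\}\big|\;2^{\Delta+5D^{-4}n^{D-2}}\sum_\cP2^{(2-M/32)|\cP|}.
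\]
Lemma \ref{le:nets} and Proposition \ref{pr:weights}(d) complete the proof of Theorem \ref{th:core}. \qed

\section{Proofs of Propositions \ref{pr:weights}--\ref{pr:face}}\label{sec:tech}

\begin{proof}[Proof of Proposition \ref{pr:weights}]
For $x\in[0,1]^d$ let $\varphi_i=x_i(1-x_i)$, $\varphi_i'=1-2x_i$ and $\Phi=\sum_i\varphi_i$. Where $\Phi\ge d/10$, set
\[
\psi_i=\log\frac{\Phi}{\Phi-\varphi_i}=\frac{\varphi_i}\Phi\big(1+O(D^{-1})\big),\qquad\Psi=\sum_i\psi_i=1+O(D^{-1}).
\]
Fix a smooth function $\chi$ with values in $[0,1]$, equal to $0$ on $(-\infty,1/10]$ and to $1$ on $[1/8,\infty)$. Define
\[
\tau=(1-D^{-4})\,\chi(\Phi/d),\qquad W_i=\tau\,\frac{\psi_i}\Psi+\frac{1-\tau}d .
\]
Then $\sum_iW_i=1$ and $\max(D^{-5},c\varphi_i/D)\le W_i\le C/D$.

We compute the divergence. One has $\partial_i\psi_i=\varphi_i'/\Phi$ and
\[
\partial_i\Psi=\varphi_i'\Big(\frac1\Phi-\sum_{j\ne i}\frac{\varphi_j}{\Phi(\Phi-\varphi_j)}\Big)
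=\varphi_i'\Big(\frac{\varphi_i}{\Phi^2}-\frac{\sum_j\varphi_j^2}{\Phi^3}\Big)+O(D^{-3}).
\]
In particular $|\dv W|\le C$ everywhere. Moreover
\[
\dv\frac\psi\Psi=\frac{\sum_i\varphi_i'}{\Phi\Psi}-\frac1{\Psi^2}\Big(\frac{\sum_i\varphi_i^2\varphi_i'}{\Phi^3}-\frac{\sum_j\varphi_j^2\,\sum_i\varphi_i\varphi_i'}{\Phi^4}\Big)+O(D^{-3}).
\]
Call $u\in Q_d$ \emph{typical} if, at $x=u/n$, we have $\Phi>d/8$ and both $|\sum_i\varphi_i\varphi_i'|$ and $|\sum_i\varphi_i^2\varphi_i'|$ are at most $\sqrt d\log d$. At a typical site,
\begin{equation}\label{eq:div}
\dv W(u/n)=(1-D^{-4})\,\frac{d-2|u|/n}{\Phi\Psi}+O(D^{-5/2}\log D).
\end{equation}

For a uniform coordinate in $[0,1]$, the means of $\varphi_i$, $\varphi_i\varphi_i'$ and $\varphi_i^2\varphi_i'$ are $1/6$, $0$ and $0$. By Hoeffding's inequality, $Q_d$ has at most $\eps n^d$ atypical sites. Omitting one or two coordinates, we see in the same way that a layer or a face has at most $\eps n^{d-1}$ of them, and the intersection of a layer and a face has at most $\eps n^{d-2}$.

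Set
\[
\tilde w(u,u+e_i)=W_i\Big(\frac{u+e_i}n\Big),\qquad\tilde r(u)=\sum_v\tilde w(u,v),\qquad w(u,v)=\frac{\tilde w(u,v)}{\max(1,\tilde r(u))}.
\]
Taylor's formula gives $\tilde r(u)\le1+n^{-1}\dv W(u/n)+O_D(n^{-2})$, and (a), (b), (c) follow. For any two consecutive layers $V_0,V_1$,
\[
\sum_{v\in V_1}(1-\col(v))=\sum_{v\in V_1}\ \sum_{i:\,v_i=0}W_i(v/n)+\sum_{u\in V_0}(\tilde r(u)-1)_+ .
\]
At a typical site with $v_i=0$, we have $W_i=D^{-4}/d$. So the first sum contributes at most $(D^{-4}+\eps)n^{D-2}$, both in (d) and in (e). Atypical sites contribute at most $\eps n^{D-2}$ to the second sum.

It remains to bound the contribution of typical sites to the second sum. In case (d), we have $d-2|u|/n=O_D(1/n)$. By \eqref{eq:div} and \eqref{eq:layer}, the contribution is at most $CD^{-3}(\log D)n^{D-2}$. In case (e), we have $d-2|u|/n\le-1/2$. Then \eqref{eq:div} is negative, and the contribution is $O_D(n^{D-3})$.
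\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:iso}]
(a) Consider the reversible chain on $L_k$ that picks a uniform pair $\{i,j\}$ and resamples $(x_i,x_j)$ uniformly given its sum. Run it from two adjacent sites $x$ and $x+e_a-e_b$, with the same pair. If the pair is $\{a,b\}$, the two copies can be made to coalesce. If it contains exactly one of $a,b$, the two sums differ by one, and the quantile coupling keeps the copies adjacent. If it contains neither, they also stay adjacent. By path coupling \cite[Th.~13.1, Ch.~14]{LP}, the spectral gap is at least $\binom D2^{-1}$. This means that
\[
\Var(Y)\le\sum_{i<j}\E\Var_{ij}(Y),
\]
where $\Var_{ij}$ is the variance along the line in the direction $e_i-e_j$.

On a line with $l$ points, $l\Var_{ij}(Y)\le\sum_t\min(t,l-t)|Y_{t+1}-Y_t|$. For the edge from $u+e_i$ to $u+e_j$, the coefficient $\min(t,l-t)$ is the minimum of $u_i+1$, $n-1-u_i$, $u_j+1$ and $n-1-u_j$. By Proposition \ref{pr:weights}(b),
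\begin{align*}
|L_k|\Var(Y)&\le CnD\sum_{u}\sum_{i<j}\min\big(w(u,u+e_i),w(u,u+e_j)\big)\,|Y_{u+e_i}-Y_{u+e_j}|\\
&\le CnD^2\sum_u\min(\alpha_u,\beta_u).
\end{align*}
The last sum is at most $\Gamma(Y)$, and \eqref{eq:layer} gives (a).

(b) We may replace the weights near $x$ by the constants $W_i=W_i(x/n)$. This changes the sum in question by $O_D(1/n)$. Call the resulting sum $\Gamma_x$, and suppose for a contradiction that $\Gamma_x<M/2$. Let $\{v,v'\}=\{x,x'\}$, with $Y_v=1$ and $Y_{v'}=0$. Let $u_0\in N(v')$ be a hole, so that $\alpha_{u_0}=0$.

If $\alpha_{v-e_i}\le1/2$, then the site $v-e_i$ contributes at least $MW_i$ to $\Gamma_x$. So these directions have total weight less than $1/2$, and $\sum_iW_i\alpha_{v-e_i}\ge1/4$.

Let $\xi_j,\xi_j'$ be independent random vectors, each equal to $e_i$ with probability $W_i$. For $0\le j\le10$ put
\[
S_j=v-\xi_0'+\xi_0+\sum_{t=1}^j(\xi_t-\xi_t'),\qquad S_j'=u_0+\xi_0+\sum_{t=1}^j(\xi_t-\xi_t').
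\]
Then $Y(S_0)=1$ with probability at least $1/4$, while $Y(S_0')=0$ always. The laws of $S_j$ and $S_j'$ have atoms at most $C/D$. So the probability that $Y$ changes in a given step of either walk is at most
\[
\frac CD\sum_u2\alpha_u\beta_u\le\frac{2C\Gamma_x}D\le CD^{-9/10},
\]
where the sum is over the sites $u$ counted in $\Gamma_x$. Hence $Y(S_{10})\ne Y(S_{10}')$ with probability at least $1/5$.

The two walks stay within distance $2$ of each other. On the above event, $S_{10}$ is therefore within distance $2$ of $u+e_1$ for some $u$ with $\alpha_u\beta_u>0$. The law of $S_{10}$ has atoms at most $11!\,(C/D)^{11}$, so there are at least $cD^{11-4}$ such sites $u$. Each of them contributes at least $cD^{-5}$. Thus $\Gamma_x\ge cD^2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:code}]
We describe $H$ by a sequence of binary answers. Each answer is given a probability that depends on the previous answers and on some auxiliary randomness, independent of $H$. The \emph{cost} of an answer is $-\log_2$ of its probability. For each realization of the auxiliary randomness, the sum of $2^{-\text{total cost}}$ over all $H$ is at most one. By Jensen's inequality, it is enough to show that the expected total cost of an admissible $H$ is at most $\ell(H)$.

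Let $r=\lceil\log D\rceil$, $\delta=D^{-r/8}$, $K=\log_2(1/\delta)$ and $\varrho=D^{-1/4}$. To \emph{encode $u$ with bias $a\in[0,1]$} means to give the answer ``$u\notin H$'' probability $(1-\delta)2^{a-1}$. The cost of the opposite answer is convex in $a$, is at most $1$ for $a=0$, and equals $K$ for $a=1$. In both cases the cost is therefore at most
\begin{equation}\label{eq:cost}
1-a+Ka\,\mathbf 1\{u\in H\}+2\delta .
\end{equation}

Let $\cC'$ be the set of sites of $\cC$ that are not irregular. The auxiliary randomness consists of independent random sets $T_0\subset\cC$ and $T\subset U\setminus F$. They contain each site independently, with probability $\delta^2$ and $\varrho$ respectively.

\smallskip
\emph{Step 1: a rough guess for $Y$.} Reveal $Y$ on $T_0\cup(\cC\setminus\cC')$, at one bit per site. The expected cost is at most $\delta^2|\cC|+|\cC\setminus\cC'|$.

Let $P$ be the symmetric Markov kernel on $V_1$ given by $P(v,v')=\sum_uw(u,v)w(u,v')$ for $v\ne v'$. It is a contraction in $\ell^1$, so
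\[
\|P^rY-Y\|_1\le r\|PY-Y\|_1=2r\sum_u\alpha_u\beta_u\le2r\,\Gamma(Y).
\]
By Proposition \ref{pr:weights}(a), row and column sums are at least $1-C/D$ at sites with at most one coordinate in $\{0,n-1\}$. Hence $P(v,v)\le C/D$ within distance $r$ of $\cC'$. There, $P$ is at most $C$ times the kernel of the walk with steps $e_j-e_i$, where $i,j$ are independent and uniform. The $r$-step law of that walk has atoms at most $r!/d^r$. Thus
\[
P^r(v,\cdot)\le(Cr/D)^r\le\delta^4,\qquad v\in\cC'.
\]
For $v\in\cC'$, let $\hat Y_v$ be the projection onto $[0,1]$ of
\[
\sum_{v'\notin\cC}P^r(v,v')Y_{v'}+\delta^{-2}\sum_{v'\in T_0}P^r(v,v')Y_{v'} .
\]
This expression has mean $P^rY(v)$ and variance at most $\delta^2$. Set $\hat Y=Y$ outside $\cC'$. Then $\hat Y$ is known from the answers so far, and
\begin{equation}\label{eq:hint}
\E\|\hat Y-Y\|_1\le2r\,\Gamma(Y)+\delta|\cC| .
\end{equation}

\smallskip
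\emph{Step 2: the sample.} Encode each $u\in T$ with bias $\hat\alpha_u=\sum_vw(u,v)\hat Y_v$. Since $\alpha=0$ on $H$, the bound \eqref{eq:cost} is at most $1-\alpha_u+K|\hat\alpha_u-\alpha_u|+2\delta$. By \eqref{eq:hint}, the expected cost of this step is at most
\begin{equation}\label{eq:step2}
\varrho\sum_{u\in U\setminus F}(1-\alpha_u)+2\varrho Kr\,\Gamma(Y)+\eps(|U|+|\cC|).
\end{equation}

\smallskip
\emph{Step 3: the other sites.} For $v\in\cC'$, let $\tilde Y_v=1$ if $N(v)$ contains no hole in $T\cup F$, and $\tilde Y_v=0$ otherwise. Set $\tilde Y=Y$ outside $\cC'$. Then $\tilde Y\ge Y$, and $\tilde Y$ is known. Let $\tilde\alpha_u=\sum_vw(u,v)\tilde Y_v$ and
\[
f_u(a)=a+\tfrac12\min\big(Ma,\row(u)-a\big),\qquad0\le a\le\row(u).
\]
This function has values in $[0,1]$ and slope at least $1/2$, and it satisfies $f_u(a)\le Ma$. Encode each $u\in U\setminus(F\cup T)$ with bias $f_u(\tilde\alpha_u)$. By \eqref{eq:cost}, the cost is at most
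\begin{equation}\label{eq:step3}
1-f_u(\alpha_u)+2\delta+(\tilde\alpha_u-\alpha_u)\big(KM\,\mathbf 1\{u\in H\}-\tfrac12\big).
\end{equation}
By admissibility, the terms of $\Gamma(Y)$ vanish outside $U\setminus F$. So the expected sum of the terms $1-f_u(\alpha_u)$ is
\begin{equation}\label{eq:main3}
(1-\varrho)\Big(\sum_{u\in U\setminus F}(1-\alpha_u)-\tfrac12\Gamma(Y)\Big).
\end{equation}

We regroup the last terms of \eqref{eq:step3} according to the sites $v\in\cC'$ with $\tilde Y_v=1$ and $Y_v=0$. For such a site, $N(v)\subset U\setminus F$, and its contribution is
\[
KM\sum_{u\in N(v)\cap H}w(u,v)-\frac12\sum_{u\in N(v)\setminus T}w(u,v).
\]
This is always at most $KM$. If $N(v)$ contains more than $\sqrt D$ holes, then $\tilde Y_v=1$ has probability at most $e^{-\varrho\sqrt D}=e^{-D^{1/4}}$. If it contains at most $\sqrt D$ holes, the first term is at most $CKMD^{-1/2}\le1/4$. The second sum is at least $1/2$ except with probability $e^{-cD}$, by Hoeffding's inequality. In both cases the expected contribution of $v$ is at most $\eps$.

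Adding the three steps, and using $2\varrho Kr\le(1-\varrho)/2-1/4$ to combine \eqref{eq:step2} with \eqref{eq:main3}, we find an expected cost of at most $\ell(H)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:face}]
We first locate the surface roughly. Fix $Z\cap(2\Z)^{D-1}$. By \eqref{eq:crude}, there are at most $4^{\lceil n/2\rceil^{D-2}}\le2^{\eps n^{D-2}}$ choices. For a site $y$, let $y^-$ and $y^+$ be obtained by rounding all its coordinates down, respectively up, to even integers. Call $y$ \emph{undecided} if $y^-\in Z$ and $y^+\notin Z$. The status of every other site is now known.

Write $\mathbf 2=(2,\dots,2)$. Since $y^+\le(y+\mathbf 2)^-$, each progression $y+\Z\mathbf 2$ contains at most one undecided site. So there are at most $2Dn^{D-2}$ undecided sites. Since $(y+e_i)^-\le y^+$, we also have:
\begin{equation}\label{eq:undec}
\text{if $y\in Z$ and $y+e_i\in Q_{D-1}\setminus Z$, then $y$ or $y+e_i$ is undecided.}
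\end{equation}

Now reveal the layers $j=k,k+1,\dots$ of $Z$ in turn. Let $B_j$ be the set of supported sites of rank $j$, which is known when we reach layer $j$. Apply Proposition \ref{pr:code} to the ranks $j$ and $j+1$, with the following choices:
\begin{itemize}
\item $\cC_j$ is the set of sites of rank $j+1$ that have an undecided lower neighbor;
\item $U_j$ is the set of sites of rank $j$ within $\ell^1$ distance $2$ of an undecided site;
\item $F_j=U_j\setminus B_j$, $H_j=U_j\setminus Z$, and $Y$ is the indicator of $B_{j+1}$.
\end{itemize}
The function $Y$ is known outside $\cC_j$, and $H_j$ determines layer $j$ of $Z$. If $Y$ is not constant on the upper neighbors of $u$, then $u\in Z$ and one of these neighbors is not in $Z$. By \eqref{eq:undec}, $u\in U_j$. So $H_j$ is admissible.

All lower neighbors of a site of $B_{j+1}$ belong to $B_j$. Hence
\[
\sum_{u\in U_j\setminus F_j}(1-\alpha_u)\le\sum_{u\in B_j}(1-\alpha_u)\le|B_j|-|B_{j+1}|+\sum_{|v|=j+1}(1-\col(v)).
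\]
The sum over $j$ telescopes. Moreover $\sum_j(|U_j|+|\cC_j|)\le CD^3n^{D-2}$, and there are $O_D(n^{D-3})$ irregular sites. Dropping the terms $-\Gamma/4$ and using Proposition \ref{pr:weights}(e), we get
\[
\sum_j\ell(H_j)\le b+(2D^{-4}+\eps)\,n^{D-2}.
\]
Applying Proposition \ref{pr:code} successively to the layers gives $\sum_Z2^{-\sum_j\ell(H_j)}\le1$, where the sum is over the down-sets with the given lower part and the given trace on $(2\Z)^{D-1}$. Summing over this trace proves the proposition.
\end{proof}

\end{document}
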